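# Direct Mott-insulator to superfluid transition of hardcore bosons on a checkerboard superlattice in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Half-filled hardcore bosons in a checkerboard potential form a Mott insulator at weak hopping and a Bose condensate at strong hopping. Simulations indicate that no other phase lies in between. We prove this in all sufficiently high dimensions, in the ground state and at every temperature. There is a single critical hopping. Below it correlations decay exponentially, and the susceptibility diverges with exponent one. Above it the condensate density is bounded below by a linear function of the distance to the transition. At zero temperature this point is the tip of the Mott lobe. The proof uses a dimer representation to compare an insulating system with a system at larger hopping, and needs no monotonicity of correlations. In three dimensions we also prove ground-state condensation for $2dt/A>1.65$. The earlier rigorous threshold was about $3.13$, and the Monte Carlo transition lies at $1.44$.

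## I. Introduction

The transition between a superfluid and a Mott insulator, observed with atoms in optical lattices [1], is the standard example of a bosonic quantum phase transition [2]. Hardcore bosons with hopping $t$ in a checkerboard potential of strength $A$ provide a model in which both phases can be established rigorously. Aizenman, Lieb, Seiringer, Solovej and Yngvason [3] proved condensation at half filling for large $x=2dt/A$ and low temperature, and a Mott gap for small $x$. Their two regimes do not meet, even as $d\to\infty$, where their condensation criterion becomes $x>2/\sqrt3$. They conjectured that a single critical line separates the phases.

Hen and Rigol [4] found such a direct transition in quantum Monte Carlo simulations. Hen, Iskin and Rigol [5] then obtained the ground-state phase diagram at all chemical potentials, with one Mott lobe ending at $x_c\approx2.02$ for $d=2$ and $x_c\approx1.44$ for $d=3$. To our knowledge, neither the directness of the transition nor the absence of further half-filled lobes has been proved in any dimension $d\ge2$.

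The corresponding statement for classical and quantum Ising models is known as sharpness [6,7]. Its proofs use the fact that correlations increase with the couplings. That property fails here. For two sites at zero temperature, for example, the local susceptibility is $(A^2+t^2)^{-1/2}$.

In this paper we prove the conjecture in high dimensions. Our tool is switching along the paths formed by two dimer configurations [8–10]. It first gives upper bounds of Simon–Lieb type [11]. Bounds of this type for quantum XY and dimer models also appear in Ref. [12], and we claim no novelty for them. The new step is a lower bound that compares two values of the hopping, only one of which must be insulating. It is modeled on tree-diagram and bubble estimates for the Ising model [13], and is related to the inequalities used in recent work on high-dimensional critical behavior [14]. Its error terms are controlled by the infrared bound of Ref. [3].

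Section II defines the model and states the results. Section III introduces the dimer representation, which is applied to the Mott lobe in Sec. IV. Section V collects consequences of the infrared bound. The direct transition is proved in Sec. VI, and Sec. VII discusses what remains open.

## II. Model

On a periodic lattice with $N=L^d$ sites and even $L\ge4$, the Hamiltonian is

$$
H=-t\sum_{\langle ij\rangle}(a_i^\dagger a_j+a_j^\dagger a_i)-\sum_i\big[\mu+A(-1)^{\sigma(i)}\big]n_i . \tag{1}
$$

The $a_i$ are hardcore boson operators, $n_i=a_i^\dagger a_i$, and $\sigma(i)$ is $0$ on even sites and $1$ on odd sites. We take $t>0$ and $A\ge0$, and set $\mu=0$ unless stated otherwise. We write

$$
J=2dt,\qquad x=J/A,\qquad J_0=A\coth(\beta A/2),
$$

with $J_0=2/\beta$ at $A=0$. The case $\beta=\infty$ means the limit at fixed $L$, with $A>0$. The ground state at $\mu=0$ is unique and half filled (Ref. [3], Appendix A).

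For $0\le\tau\le\beta$, define the Green function, the susceptibility and the condensate density by

$$
G_{ij}(\tau)=\frac{\mathrm{Tr}\,[e^{-(\beta-\tau)H}a_i\,e^{-\tau H}a_j^\dagger]}{\mathrm{Tr}\,e^{-\beta H}},\qquad
\chi_L=\sum_j\int_0^\beta G_{ij}(\tau)\,d\tau,\qquad
\rho_L=\frac1{N^2}\sum_{ij}\langle a_i^\dagger a_j\rangle .
$$

The matrix $G(\tau)$ is real, symmetric and positive semidefinite, with entries in $[0,1]$. It is invariant under even translations. An odd translation combined with particle-hole exchange is also a symmetry of $H$, and it sends $\tau$ to $\beta-\tau$. Hence the matrices $\int_0^\beta G\,d\tau$ and $S=G(0)+G(\beta)$ are invariant under all translations. We denote their Fourier transforms by $\tilde\chi_k$ and $S_k$.

Let $E_r$ be the lowest energy with $N/2+r$ particles, so that $E_{-r}=E_r$, and let $\Delta_L=E_1-E_0$. The limit $\chi(J)=\lim_{L\to\infty}\chi_L(J)$ exists in $(0,\infty]$, as shown in Sec. IV.

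**Theorem 1.** There are constants $d_0$ and $c>0$ with the following property. For all $d\ge d_0$, $A$ and $\beta$, there is a $J_c\in[J_0,4J_0]$ such that:

(a) For $J<J_c$, $G_{ij}(\tau)$ decays exponentially in $|i-j|$, uniformly in $\tau$ and large $L$, and

$$
\frac1{J_c-J}\le\chi(J)\le\frac8{J_c-J}.
$$

(b) For $J>J_c$,

$$
\liminf_{L\to\infty}\rho_L\ge c\,\min\{1,(J-J_c)/J_0\}.
$$

(c) At $\beta=\infty$, put $x_c=J_c/A$. Then $\Delta_L\to0$ for $x\ge x_c$. For $x<x_c$, every limit point $\Delta$ of $\Delta_L$ obeys

$$
(x_c-x)/8\le\Delta/A\le3\sqrt{x_c-x}.
$$

Moreover, $1\le x_c\le1+3/(4d)+O(d^{-2})$.

The second result does not require large $d$. Let $\gamma_k=d^{-1}\sum_\alpha\cos k_\alpha$, let a bar denote the Brillouin-zone average, and set

$$
I=\overline{(1-\gamma^2)^{-1/2}},\qquad I'=\overline{(1-\gamma^2)^{1/2}},\qquad y_d=1/I-I+I' .
$$

**Theorem 2.** Let $\beta=\infty$.

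(a) In any dimension, the half-filled state is the unique ground state precisely for $|\mu|<\Delta_L$, and

$$
\max\{\chi_L^{-2},\,A^2-J^2\}\le\Delta_L^2\le(A+2J)/\chi_L .
$$

(b) For $d\ge3$, $\liminf_L\rho_L>0$ whenever $\max\{1/x,(2d)^{-1/2}\}<y_d$. For $d=3$ this holds for all $x>1.65$.

Below, $C$ denotes constants independent of all parameters.

## III. Dimer representation

Fix a finite $\beta$ and let $\epsilon=\beta/n$. Place a black and a white vertex at each point $(i,s)$, where $s\in\mathbb Z_n$ labels time. Join black $(i,s)$ to:

- white $(i,s)$, by an *idle* edge of weight $1$;
- white $(i,s+1)$, by an edge of weight $\exp\{\epsilon[\mu+A(-1)^{\sigma(i)}]\}$;
- white $(j,s+1)$ for each neighbor $j$ of $i$, by a *hop* of weight $\epsilon t$.

Edges of the first two kinds are *line edges*. Every vertex has exactly two of them. An edge $e$ has weight $\lambda_e$, black end $b_e$ and white end $w_e$.

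The weight of a matching is the product of its edge weights. Its uncovered vertices are its *sources*. Let $G(Y)$ be the total weight of the matchings with source set $Y$, divided by that of the perfect matchings. We write $G(b,w)$ for one black and one white source.

In a perfect matching, the non-idle edges form disjoint world lines. The total weight is therefore $\mathrm{Tr}\,T^n$, where the matrix element of $T$ between two occupied sets is the permanent of the edge weights joining them. Thus $T=1-\epsilon H+O(\epsilon^2)$.

A black source ends a world line and inserts $a_i$. A white source inserts $a_j^\dagger$. It follows that $G(b,w)$ converges uniformly to $G_{ij}(\tau)$, where $\tau$ is the time from $w$ to $b$ modulo $\beta$. Functions with more sources converge in the same way. We always send $\epsilon\to0$ first, so that $\epsilon$ times a sum over vertices becomes a space-time integral.

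The union of two matchings consists of cycles, including doubled edges, and paths. The ends of the paths are the vertices that are sources of exactly one matching. To *switch* a path is to exchange its edges between the two matchings. This moves each end to the other source set and is its own inverse. It preserves the product of the weights if the edges of the path have the same weights in both systems.

Superpose a matching having $2r$ sources on a perfect matching. The path from the black source $b_1$ ends at a white source. Switching it, and using induction on $r$, gives

$$
G(\{b_1,\dots,b_r,w_1,\dots,w_r\})\le\sum_{\pi}\prod_{\alpha=1}^r G(b_\alpha,w_{\pi(\alpha)}), \tag{2}
$$

where $\pi$ runs over permutations.

For two systems of weights $\lambda$ and $\lambda'$ on the same vertices, we also have

$$
G'(b,w)\le G(b,w)+\sum_e|\lambda_e-\lambda_e'|\,G(b,w_e)\,G'(b_e,w). \tag{3}
$$

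To prove this, split each edge into a common edge of weight $\min(\lambda_e,\lambda'_e)$ and a parallel *extra* edge that carries the difference and belongs to one system only. Superpose a primed matching with sources $\{b,w\}$ on an unprimed perfect matching, and follow the path from $b$.

If the path has no extra edge, switch it. This gives the first term. Otherwise delete its first extra edge $e$, and switch the part that starts at $b$. Whichever matching contained $e$, the unprimed sources are now $\{b,w_e\}$ and the primed sources are $\{b_e,w\}$. For given $e$ the operation is injective, which gives the second term.

## IV. Boundary of the Mott lobe

### A. Susceptibility and decay of correlations

Apply Eq. (3) to two values of the hopping and sum over $w$. This gives $|\chi_L(J)-\chi_L(J')|\le|J-J'|\chi_L(J)\chi_L(J')$, that is,

$$
\left|\frac1{\chi_L(J)}-\frac1{\chi_L(J')}\right|\le|J-J'|,\qquad \frac1{\chi_L(0)}=J_0 . \tag{4}
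$$

Next, let the primed system be the torus of side $L\ge\ell+2$, with $\ell\ge4$ even. For the unprimed system, take a cube of side $\ell$ containing the site $i$ of $b$, close it periodically, and isolate all other sites.

Only edges whose white end is in the cube contribute to Eq. (3). Each of the $2d\ell^{d-1}$ pairs of a boundary site and an outward direction supplies two such edges. Averaging over the position of the cube shows that, for some position,

$$
\sum_e|\lambda_e-\lambda_e'|\,G(b,w_e)\le\theta:=2J\chi_\ell/\ell .
$$

Summing Eq. (3) over $w$ gives $\chi_L\le\chi_\ell+\theta\chi_L$. If $j$ is outside the cube, the first term of Eq. (3) vanishes and the inequality can be iterated. For $\theta<1$ we obtain

$$
\chi_L\le\frac{\chi_\ell}{1-\theta},\qquad G_{ij}(\tau)\le\theta^{\lfloor|i-j|_\infty/\ell\rfloor}. \tag{5}
$$

If $\liminf_\ell\chi_\ell$ is finite, then $\theta\to0$ along a sequence attaining it. Hence $\chi(J)$ always exists, and $\chi(J)<\infty$ implies exponential decay and $\rho_L\to0$. Equations (4) and (5) persist at $\beta=\infty$.

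We now define

$$
J_c=\inf\{J:\chi(J)=\infty\}.
$$

By Eq. (4), $J_c\ge J_0$. If $J_c$ is finite, then $\chi(J_c)=\infty$ and $\chi(J)\ge1/(J_c-J)$ for $J<J_c$.

### B. Charge gap

Apply Eq. (2) in the ground state, creating $r$ particles on distinct sites and removing them from the same sites a time $\tau$ later. The right side is at most $r!\,e^{-r\tau\Delta_L}$. The left side is at least a positive constant times $e^{-\tau(E_r-E_0)}$, because the ground state of each sector has positive amplitudes. Letting $\tau\to\infty$ gives

$$
E_r-E_0\ge|r|\Delta_L .
$$

So the half-filled state is the unique ground state exactly for $|\mu|<\Delta_L$. This justifies the single-defect criterion used in Ref. [5].

At $\mu=\Delta_L$, the sectors $r=0$ and $r=1$ both contain ground states. Let $X_{\rm e}$ and $X_{\rm o}$ be the row sums of $\int G\,d\tau$ on the even and odd sublattices at this $\mu$. Then $X=\max(X_{\rm e},X_{\rm o})$ diverges as $\beta\to\infty$.

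Comparison with $\mu=0$ through Eq. (3) gives $X\le\chi_L+\mu\chi_LX$. Divergence therefore requires $\Delta_L\ge1/\chi_L$.

If $\mu<A$, comparison with $t=0$ gives

$$
X_{\rm e}\le\frac{1+JX_{\rm o}}{A+\mu},\qquad X_{\rm o}\le\frac{1+JX_{\rm e}}{A-\mu}.
$$

Divergence then requires $J^2\ge A^2-\Delta_L^2$. This inequality is trivial if $\Delta_L\ge A$.

For the upper bound, let $a_k$ be the normalized Fourier transform of $a_i$. A direct commutation gives, at any temperature,

$$
F_k:=\langle[a_k,[H,a_k^\dagger]]\rangle=AM+2Jg+4J\zeta\gamma_k . \tag{6}
$$

Here $M=(-1)^{\sigma(i)}\langle2n_i-1\rangle$, while $g=\langle a_i^\dagger a_j\rangle$ and $\zeta=-\langle(n_i-\frac12)(n_j-\frac12)\rangle$ refer to nearest neighbors. Thus $F_k\le A+2J$.

In the ground state, $\chi_L$ and $F_{k=0}$ are the moments of order $-1$ and $+1$ of one spectral measure, supported on energies at least $\Delta_L$. Hence $\Delta_L^2\chi_L\le A+2J$. This proves Theorem 2(a).

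## V. Infrared bounds

Reflection positivity gives the following bound for all $A$ and $\beta$ at $\mu=0$ (Ref. [3], Sec. III, following Ref. [15]):

$$
\tilde\chi_k\le\frac1{J(1-\gamma_k)},\qquad k\ne0 . \tag{7}
$$

The diagonal momentum-space element of $G(\tau)$ has the form $\int e^{-\tau\omega}d\nu_k(\omega)$ with $\nu_k\ge0$. The quantities $\tilde\chi_k$, $F_k$ and $S_k$ are the integrals against $\nu_k$ of $(1-e^{-\beta\omega})/\omega$, $\omega(1-e^{-\beta\omega})$ and $1+e^{-\beta\omega}$, respectively. In particular $F_k\ge0$.

The inequality $\coth y\le1+1/y$ for $y>0$ and the Cauchy–Schwarz inequality give

$$
S_k\le\sqrt{F_k\tilde\chi_k}+2\tilde\chi_k/\beta . \tag{8}
$$

We also have the sum rules

$$
\frac1N\sum_kS_k=1,\qquad\frac1N\sum_k\gamma_kS_k=2g,\qquad S_{k=0}=2N\rho_L . \tag{9}
$$

### A. Condensation near the tip of the lobe

To prove Theorem 2(b), suppose that $\rho_L\to0$ along a subsequence. Pass to a further subsequence on which $M$, $g$ and $\zeta$ converge, and put $r^2=M/x+2g$ with $r\ge0$.

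Positivity of $F_k$ at $\gamma_k=\pm1$ gives $|4\zeta|\le r^2$. Equations (6)–(8) give

$$
S_k\le\sqrt{\frac{r^2+4\zeta\gamma_k}{1-\gamma_k}} . \tag{10}
$$

The shift $k\to k+\boldsymbol\pi$, with $\boldsymbol\pi=(\pi,\dots,\pi)$, reverses the sign of $\gamma_k$. By Cauchy–Schwarz, the mean of the right side of Eq. (10) over $\pm\gamma$ is at most $r/\sqrt{1-\gamma^2}$. The first sum rule therefore gives $r\ge1/I$.

In spin language, $S_k=4\langle\hat S^x_k\hat S^x_{-k}\rangle=4\langle\hat S^y_k\hat S^y_{-k}\rangle$ and $|\langle[\hat S^x_k,\hat S^y_{-k-\boldsymbol\pi}]\rangle|=|M|/2$. The uncertainty relation then reads

$$
S_kS_{k+\boldsymbol\pi}\ge M^2 .
$$

Taking $\gamma_k\to0$ in Eq. (10) shows that $|M|\le r$.

For $\gamma_k>0$, put $R=\sqrt{(1+\gamma_k)/(1-\gamma_k)}$. Then $S_k\le rR$ and $S_{k+\boldsymbol\pi}\ge M^2/(rR)$. The second sum rule gives

$$
2g\le\overline{\mathbf 1_{\gamma>0}\,\gamma\Big(rR-\frac{M^2}{rR}\Big)}
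= r(I-I')+\frac{r^2-M^2}{r}\;\overline{\mathbf 1_{\gamma>0}\,\gamma/R}.
$$

The last average is at most $\frac12\overline{|\gamma|}\le\frac12(2d)^{-1/2}$. Consequently,

$$
r^2\le r(I-I')+\frac{r-|M|}{\sqrt{2d}}+\frac{|M|}x
\le r\big[I-I'+\max\{1/x,(2d)^{-1/2}\}\big].
$$

Together with $r\ge1/I$, this contradicts the hypothesis of Theorem 2(b).

The integrals $I$ and $I'$ are those of spin-wave theory. For $d=3$ their known values are $I\approx1.157$ and $I'\approx0.903$ [16], so $y_3\approx0.61>1/1.65$. For large $d$, expanding with $\overline{\gamma^2}=1/(2d)$ gives $y_d=1-3/(4d)+O(d^{-2})$.

### B. Estimates in high dimensions

For $d\ge9$, the average $\overline{(1-\gamma)^{-4}}$ is bounded uniformly in $d$. Indeed, it is finite at $d=9$, and Jensen's inequality applies because $\gamma$ is the mean of its versions on all sets of nine coordinates. Also $\overline{\gamma^4}\le3/(2d)^2$. By Cauchy–Schwarz, for $L$ large enough depending only on $d$,

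$$
\frac1N\sum_{k\ne0}\frac{\gamma_k^{2\alpha}}{(1-\gamma_k)^2}\le\frac C{d^{\alpha}},\qquad \alpha=0,1. \tag{11}
$$

Let $J\ge J_0/2$. Since $J_0\ge\max(A,2/\beta)$, Eq. (8) gives $S_k\le5/(1-\gamma_k)$. Equations (9) and (11) then imply

$$
g\le\rho_L+Cd^{-1/2}. \tag{12}
$$

Let $W=N^{-1}\sum_{k\ne0}(1-\gamma_k)^{-1}$, so that $W\le1+Cd^{-1/2}$. For $J\ge4J_0$, summing Eq. (8) and using Cauchy–Schwarz gives

$$
1-2\rho_L\le\sqrt{W(1/4+2g)}+W/4 .
$$

With Eq. (12) and $d$ large, this forces

$$
\rho_L\ge1/20\qquad(J\ge4J_0). \tag{13}
$$

In particular, $J_c\le4J_0$.

We also need a bubble diagram involving two hoppings $J,J'\ge J_0/2$. Primes refer to $J'$, and we drop the index $L$. Let $D$ be the matrix that averages over nearest neighbors. For finite $\beta$, define $B$ as the largest diagonal entry of the four matrices

$$
\int_0^\beta D^\alpha G(\tau)\,DG'(\beta-\tau)\,d\tau,\qquad
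\int_0^\beta DG'(\beta-\tau)\,D^\alpha G(\tau)\,d\tau,\qquad\alpha=0,1 .
$$

We claim that

$$
B\le8\rho'\chi+\frac C{J_0\sqrt d}. \tag{14}
$$

Let $\Pi$ project on functions that are constant on each sublattice. It commutes with $D$, $G$ and $G'$. Insert $1=\Pi+(1-\Pi)$ between the two factors. We use the matrix inequality $0\le G(\tau)\le S$, which follows from $e^{-\tau\omega}\le1+e^{-\beta\omega}$.

Each entry of $G'\Pi$ is an average of $G'_{ij}$ over a block of $N^2/4$ entries. It is therefore at most $4N^{-2}\sum_{ij}S'_{ij}=8\rho'$. So the $\Pi$ part is at most $8\rho'\chi$.

For the other part, $D^2$ commutes with $G$, and rows or columns on the same sublattice have equal norms. The time-integrated squared norm of any row or column of $D^\alpha G(1-\Pi)$ is thus at most

$$
\frac2N\int_0^\beta\mathrm{Tr}\,[D^{2\alpha}(1-\Pi)G(\tau)^2]\,d\tau
\le\frac2N\sum_{k\ne0}\gamma_k^{2\alpha}S_k\tilde\chi_k\le\frac C{J_0d^\alpha}.
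$$

The same holds for $G'$. Cauchy–Schwarz now gives Eq. (14).

## VI. Onset of condensation

### A. A lower comparison inequality

Let $J<J'$, $\delta=J'-J$ and $\kappa=\delta\chi$. We prove that, for all $d$, $L$ and finite $\beta$,

$$
\kappa\Big[1-(1+2\kappa)\big(9g'+9B/\chi+12JB\big)\Big]\le1 . \tag{15}
$$

This says that $\kappa$ can exceed one appreciably only if $g'$ or $B$ is appreciable. In high dimensions, Eqs. (12) and (14) allow that only when the primed system has a condensate.

**Good and bad pairs.** Represent the primed system by adding an extra edge of weight $\epsilon\delta/2d$ parallel to each hop. All other edges are called ordinary.

Fix $b$, $w$ and an extra edge $e$, and write $o=w_e$. Consider an unprimed matching $\omega_1$ with sources $\{b,o\}$ and a primed matching $\omega_2$ with sources $\{b_e,w\}$. The total normalized weight of such pairs is $G(b,o)G'(b_e,w)$.

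Let $P$ be the path of $\omega_1\cup\omega_2$ that starts at $o$. It leaves white vertices along $\omega_2$ and black vertices along $\omega_1$. It ends at $b$ or at $w$, and it is trivial if $o=w$. Call the pair *good* if $P$ ends at $b$ and contains no extra edge, and *bad* otherwise. Let $U_e(b,w)$ be the normalized weight of the bad pairs.

Given a good pair, switch $P$ and add $e$ to $\omega_2$. The result is a perfect unprimed matching and a primed matching with sources $\{b,w\}$. In their union, $e$ is the first extra edge on the path from $b$. Both $e$ and the original pair can therefore be recovered, and

$$
G'(b,w)\ge\sum_{e\ \rm extra}\lambda_e\big[G(b,w_e)G'(b_e,w)-U_e(b,w)\big]. \tag{16}
$$

**Marking a bad pair.** Add an independent perfect unprimed matching $\omega_0$, whose total normalized weight is one. Let $Q$ be the path of $\omega_1\cup\omega_0$ from $o$ to $b$. We mark two vertices:

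- $v$ is the first white vertex of $P$ that either equals $w$ or is covered by an extra edge of $\omega_2$. It exists because the pair is bad. If $v\ne w$, call that extra edge $e'$.
- $u$ is the last vertex of $P$, up to and including $v$, that lies on $Q$.

The vertex $u$ is white. Otherwise $P$ would continue along the $\omega_1$ edge at $u$, which belongs to $Q$.

We next mark an edge $f$ of $Q$ at $u$, with black end $p$. If $u=o$, there is only one choice. Otherwise there are two. We take a hop if possible, by any fixed rule, and the idle edge if both are line edges.

If $u\ne v$, we also mark the edge $f'$ of $\omega_2$ at $u$, with black end $q$. This edge is ordinary, and $q\notin Q$. Since $u$ has only two line edges, the marks satisfy the following constraint:

$$
\text{if }u\notin\{o,v\},\text{ then either }f\text{ is a hop, or }f\text{ is idle and }f'\text{ is a hop.} \tag{17}
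$$

**Bounding the bad weight.** Perform three operations.

1. Delete $f$ from its matching, and switch the path of $\omega_1\cup\omega_0$ that starts at $b$. This path may be trivial. Whichever matching contained $f$, the sources of $\omega_0$ are now $\{b,u\}$ and those of $\omega_1$ are $\{p,o\}$.
2. If $v\ne w$, delete $e'$ from $\omega_2$.
3. If $u\ne v$, delete $f'$ from $\omega_2$ and switch the part of $P$ from $q$ to $v$. This part avoids $Q$, so step 1 did not change it. It is now a complete path of $\omega_1\cup\omega_2$, and all its edges are ordinary.

At the end, $\omega_1$ has sources $\{p,o\}$ if $u=v$, and $\{p,q,o,v\}$ if $u\ne v$. The matching $\omega_2$ has sources $\{b_e,u\}$ if $v=w$, and $\{b_e,b_{e'},w,u\}$ if $v\ne w$.

For fixed marks, the map is injective. We undo step 3 by switching the path from $q$, and restore $f'$ and $e'$. We then switch the path of $\omega_1\cup\omega_0$ from $b$. Finally, we return $f$ to $\omega_0$ if that matching is not perfect, and to $\omega_1$ otherwise.

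The product of the weights changes only by the weights of the deleted edges. Applying Eq. (2) to the functions with four sources gives

$$
U_e(b,w)\le\sum_{u,v}G(b,u)\,\Psi(u,v)\,\Phi(u,v), \tag{18}
$$

where

$$
\Psi=\mathbf 1_{u=v}\sum_f\lambda_f\,G(p,o)+\mathbf 1_{u\ne v}\sum_{f,f'}\lambda_f\lambda_{f'}\big[G(p,o)G(q,v)+G(q,o)G(p,v)\big],
$$

$$
\Phi=\mathbf 1_{v=w}\,G'(b_e,u)+\sum_{e'\ni v}\lambda_{e'}\big[G'(b_e,w)G'(b_{e'},u)+G'(b_e,u)G'(b_{e'},w)\big].
$$

The sums over $f$ and $f'$ run over the allowed marks.

**Summation.** Sum Eq. (16) over $b$ and $w$ with the factor $\epsilon^2/(\beta N)$. As $\epsilon\to0$, the left side tends to $\chi'$, and the first term on the right tends to $\delta\chi\chi'$.

Write $DG'(v,u)$ for the average of $G'(\cdot,u)$ over the black vertices joined to $v$ by a hop, and similarly for $DG$. In Eq. (18), the sum over $b$ gives $\chi$. To leading order in $\epsilon$, the sum over $w$ gives

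$$
\epsilon\sum_w\Phi=\epsilon\big[(1+\delta\chi')G'(b_e,u)+\delta\chi'\,DG'(v,u)\big].
$$

Summing also over the extra edges $e$ at $o$, we obtain

$$
\chi'\ge\delta\chi\chi'-\delta\chi(1+\delta\chi')\,\mathcal E, \tag{19}
$$

$$
\mathcal E=\limsup_{\epsilon\to0}\,\max_o\;\epsilon\sum_{u,v}\Psi(u,v)\big[DG'(o,u)+DG'(v,u)\big].
$$

In this limit, vertices joined by a line edge become the same space-time point, and $DG'(u,u)$ becomes $g'$. There are four cases.

1. For $u=v=o$, there is a single bounded term multiplied by $\epsilon$. It vanishes in the limit.
2. For $u=v\ne o$, only the idle choice of $f$ survives, and $\Psi\to G(u,o)$. The contribution is at most $B+g'\chi$.
3. For $u=o\ne v$, there are at most four pairs of line edges. Since $G\le1$, we have $\Psi\le8G(o,v)$ in the limit. The contribution is at most $8(g'\chi+B)$.
4. For $u\notin\{o,v\}$, the constraint (17) supplies a hop. To leading order,
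$$
\Psi\le3\epsilon J\big[DG(u,o)G(u,v)+G(u,o)DG(u,v)\big].
$$
In terms containing $DG'(o,u)$, the integral over $v$ gives $\chi$, and that over $u$ gives at most $B$. In terms containing $DG'(v,u)$, the integral over $v$ gives at most $B$, and that over $u$ gives $\chi$. The contribution is at most $12J\chi B$.

Thus $\mathcal E\le9B+9g'\chi+12J\chi B$. Divide Eq. (19) by $\chi'$, and use $1/\chi'+\delta\le(1+2\kappa)/\chi$, which follows from Eq. (4). This proves Eq. (15).

### B. Proof of the direct transition

Take $J_0/2<J<J'\le4J_0$, with $d$ and $L$ large. Equation (4) gives $1/\chi\le5J_0$. Inserting Eqs. (12) and (14) into Eq. (15) yields

$$
\kappa\Big\{1-C(1+\kappa)\big[d^{-1/2}+\rho'(1+J_0\chi)\big]\Big\}\le1 .
$$

The constant and the required size of $L$ do not depend on $\beta$. The inequality therefore also holds at $\beta=\infty$.

If $\kappa=8$, then $\chi=8/\delta$, and we get $7/8\le C(d^{-1/2}+\rho'J_0/\delta)$. Choose $d_0$ so that the first term on the right is at most $1/2$, and so that Eq. (13) holds. There is then a constant $c>0$ such that

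$$
(J'-J)\,\chi_L(J)=8\quad\Longrightarrow\quad\rho_L(J')\ge c\,\frac{J'-J}{J_0}. \tag{20}
$$

*Part (b).* Let $J_c<J'\le4J_0$. The function $(J'-J)\chi_L(J)$ is continuous in $J$. By Eq. (4), it is at most $7$ at $J=J_0/2$.

Since $\chi(J)\ge1/(J_c-J)$, the function exceeds $8$ at some fixed $J<J_c$ for all large $L$. It therefore equals $8$ somewhere in $(J_0/2,J_c)$. Equation (20) gives $\rho_L(J')\ge c(J'-J_c)/J_0$. The range $J'\ge4J_0$ is covered by Eq. (13).

*Part (a).* Exponential decay and the lower bound on $\chi$ were proved in Sec. IV A. For the upper bound, let $J_0/2<J<J'<J_c$, and suppose that $(J'-J)\chi(J)>8$.

For large $L$ there is then a $J_L\in(J,J')$ with $(J'-J_L)\chi_L(J_L)=8$. Equation (4) gives $\frac98(J'-J_L)\ge1/\chi_L(J')$, which stays bounded away from zero. By Eq. (20), so does $\rho_L(J')$. This contradicts exponential decay at $J'$.

Letting $J'\uparrow J_c$ gives $\chi(J)\le8/(J_c-J)$. For $J\le J_0/2$, the same bound follows from $\chi\le2/J_0$ and $J_c\le4J_0$.

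*Part (c).* At $\beta=\infty$ we have $J_0=A$, so $A+2J\le9A$ for $J<J_c$. Theorem 2(a) and part (a) give the bounds on $\Delta$.

For $J>J_c$, condensation and Sec. IV A imply $\chi=\infty$. This also holds at $J_c$. Hence $\Delta_L\to0$ for all $J\ge J_c$. Finally, Theorem 2(b) gives $x_c\le1/y_d=1+3/(4d)+O(d^{-2})$. This completes the proof of Theorem 1.

## VII. Conclusions

We have proved that half-filled hardcore bosons on a checkerboard superlattice undergo exactly one transition as the hopping increases, provided the dimension is large enough. This establishes the conjecture of Ref. [3] in those dimensions, at every temperature. The case $A=0$ gives sharpness of the thermal transition of the spin-1/2 XY model.

At zero temperature there is a single half-filled Mott lobe, and condensation begins exactly at its tip. The lobe contains the mean-field lobe. Its width near the tip is bounded above by the square-root law assumed for $d>2$ in Ref. [5].

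In three dimensions, Theorem 2(b) lowers the rigorous condensation threshold from $x\approx3.13$ in Ref. [3] to $x=1.65$. This is within 15% of the Monte Carlo transition.

The argument has definite limits. We have not computed $d_0$, and the proof needs a small bubble diagram, so directness in $d=2$ and $d=3$ still rests on simulations. Condensation is proved only at $\mu=0$, where Eq. (7) is available. We also have not determined the condensate density at $J_c$ itself, or a matching upper bound on its growth.
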